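\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{problem}{Problem}

\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diam}{diam}
\newcommand{\g}{\mathfrak{g}}

\begin{document}

\title[Optimal maps on compact symmetric spaces]{Smoothness and Lipschitz properties for\\ optimal maps on compact symmetric spaces}
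\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Optimal transport maps between smooth positive densities on a closed Riemannian manifold are in general discontinuous. We prove that they are smooth diffeomorphisms on every compact symmetric space, and more generally on the base of every Riemannian submersion from a compact Lie group with a bi-invariant metric. On normal homogeneous spaces we also bound their Lipschitz constants, independently of the dimension, in terms of a positive lower Ricci bound and the Lipschitz constants of the logarithms of the densities. The proofs lift the problem to a Hilbert space through the parallel transport map, whose austere fibers turn the transport equation into a flat Monge--Amp\`ere equation.
\end{abstract}

\maketitle

\section*{Introduction}

An \emph{optimal map} moves one distribution of mass onto another at the least cost. To be precise, let $f_0$ and $f_1$ be probability densities on a closed connected Riemannian manifold $M$. A map $T:M\to M$ pushing $f_0\,d\mathrm{vol}$ forward to $f_1\,d\mathrm{vol}$ is \emph{optimal} if it minimizes
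\[
\int_M d(x,T(x))^2 f_0(x)\,d\mathrm{vol}(x)
\]
among all such maps. McCann \cite{McC01} proved that $T$ exists, is unique almost everywhere and has the form $\exp\nabla u$. A basic problem is to decide on which manifolds $T$ is smooth whenever $f_0$ and $f_1$ are smooth and positive (\cite[Chapter 12]{Vil09}).

In \cite{MTW05} Ma, Trudinger and Wang found a fourth order condition on the cost which governs the local theory. Loeper \cite{Loe09} showed that its weak form is necessary even for continuity, and Kim \cite{Kim08} showed that it can fail under positive sectional curvature. The cut locus is a second obstacle, since the equation for $u$ is singular there. Smoothness has been established for flat tori (\cite{Cor99}), round spheres (\cite{DL06}, \cite{Loe11}) and certain of their quotients and perturbations (e.g.\ \cite{KM12}, \cite{DG10}, \cite{LV10}). Figalli, Kim and McCann \cite{FKM13} settled products of round spheres, where flat planes and conjugate points are present together. The same two features occur in all symmetric spaces of compact type and higher rank, such as $SU(3)$ and the Grassmannians.

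There is also a quantitative problem, which goes back to the contraction theorem of Caffarelli \cite{Caf00}: to bound the Lipschitz constant of a transport map independently of the dimension. Fathi, Mikulincer and Shenfeld \cite{FMS24} obtained such bounds for log-Lipschitz changes of density, on Euclidean spaces and on manifolds including spheres (see also \cite{Lop25}, and \cite{AHZ26} for contracting maps). Their maps come from a heat flow and are in general \emph{not} optimal. They conjectured that in the Gaussian case the optimal map obeys a dimension-free bound as well.

We approach both problems through submanifold geometry in Hilbert spaces. For a compact connected Lie group $G$ with a bi-invariant metric, the \emph{parallel transport map} $\Phi:L^2([0,1],\g)\to G$ is a Riemannian submersion whose fibers are minimal in a regularized sense (\cite{KT93}, \cite{TT95}, \cite{HLO06}). Morimoto \cite{Mor20}, following Koike \cite{Koi02}, computed by Fourier series the principal curvatures of submanifolds lifted through this map and studied when they are \emph{austere}, that is, symmetric about zero. The map $\Phi$ has met optimal transport before. Kim and McCann \cite{KM12} showed that nonnegative cross-curvature descends along Riemannian submersions, and Lebedeva, Petrunin and Zolotov \cite{LPZ19} used $\Phi$ to show that biquotients satisfy the weak Ma--Trudinger--Wang condition and have convex injectivity domains. So the known necessary conditions (\cite{FRV11}) hold on a compact symmetric space $M$, and we are led to ask:
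\begin{enumerate}
\item[] Question A: \emph{If $f_0$ and $f_1$ are smooth and positive, is $T$ smooth?}
\item[] Question B: \emph{If $\log f_0$ and $\log f_1$ are Lipschitz, is $\Lip(T)$ bounded independently of $\dim M$?}
\end{enumerate}
As far as we know, Question A has been open for the irreducible spaces of rank at least two, and Question B already for spheres.

In this paper we answer both questions affirmatively. Theorem \ref{smooth} answers Question A for the base of any Riemannian submersion from $G$. Theorem \ref{lip} answers Question B whenever the fibers of that submersion are minimal, in particular for all normal homogeneous spaces. For instance, if $\Ric\ge\rho>0$, $f_0$ is constant and $\log f_1$ is $L$-Lipschitz, then
\[
\Lip(T)\le\exp\bigl(L^2/\rho+\sqrt{2L^2/\rho}\,\bigr),
\]
and both terms in the exponent have the right order (Example \ref{sphere}). Our densities are always at least Lipschitz. Continuity of $T$ for merely measurable densities (\cite{FRV11}) is a separate problem, about which we neither use nor prove anything. Results on it can be combined with local estimates to yield smoothness, as in \cite{FKM13}, but the constants then depend on the manifold.

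The proof has two main steps. First, a Fourier computation modelled on \cite[Section 3]{Mor20} identifies the Jacobian of a transport map on $G$ with a regularized determinant of the Hessian of a convex function on the Hilbert space. Such determinants are familiar from Wiener space (\cite{FU04}). Second, we apply to this flat equation a two-point maximum principle. Its test function is the one which Andrews and Clutterbuck \cite{AC11} used for the fundamental gap.

The sections are arranged in the following way. Section 1 collects the finite dimensional facts that we need. Section 2 lifts potentials through the parallel transport map. Section 3 computes the Jacobian from the principal curvatures of the fibers, and Section 4 proves the a priori estimate. Questions A and B are answered in Sections 5 and 6, and Section 7 lists what remains open.

\section{Optimal maps and the cut locus}

Let $M$ be a closed connected Riemannian manifold. For $u\in C^2(M)$ set $T_u(x):=\exp_x\nabla u(x)$. We write $\Jac$ for the absolute value of the Jacobian determinant. If $T_u$ is a diffeomorphism, it pushes $e^{F_0}d\mathrm{vol}$ forward to $e^{F_1}d\mathrm{vol}$ exactly when
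\begin{equation}\label{MA}
\log\Jac T_u=F_0-F_1\circ T_u .
\end{equation}
Throughout, $L_i$ denotes a Lipschitz constant of $F_i$.

Let $\mathcal I\subset TM$ be the open set of all $\eta\in T_xM$ such that $\exp t\eta$, $0\le t\le1$, is minimizing and does not end at a cut point of $x$. For $\eta\in\mathcal I$ let $j(\eta)>0$ be the Jacobian of $\exp_x$ at $\eta$, and $H(\eta)$ the Hessian at $x$ of $\frac12d(\cdot,\exp\eta)^2$. Both are smooth on $\mathcal I$. We use two standard facts (see \cite[Propositions 4.1 and 2.5]{CMS01}). First, wherever $\nabla u\in\mathcal I$,
\begin{equation}\label{jac}
\Jac T_u=j(\nabla u)\,|\det W_u|,\qquad W_u:=\nabla^2u+H(\nabla u).
\end{equation}
Second, if $x$ is a cut point of $y$ and $\psi:=d(\cdot,y)^2$, then
\begin{equation}\label{cut}
\inf_{0\ne\zeta\in T_xM}|\zeta|^{-2}\bigl\{\psi(\exp\zeta)+\psi(\exp(-\zeta))-2\psi(x)\bigr\}=-\infty .
\end{equation}

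\begin{defi}
Let $\Lambda\ge1$. We call $u\in C^2(M)$ \emph{$\Lambda$-regular} if $-1\le\nabla^2u\le\Lambda$ and, for all $x,z\in M$,
\begin{equation}\label{growth}
u(z)+\tfrac12d(z,T_ux)^2\ge u(x)+\tfrac12|\nabla u(x)|^2+\tfrac1{2\Lambda}d(z,x)^2 .
\end{equation}
\end{defi}

\begin{lem}\label{finite}
Let $u$ be $\Lambda$-regular.
\begin{enumerate}
\item[(i)] $\nabla u$ takes values in a compact subset of $\mathcal I$ which depends only on $M$ and $\Lambda$. Moreover $W_u\ge\Lambda^{-1}$, and $T_u$ is a $C^1$-diffeomorphism.
\item[(ii)] $T_u$ is the unique optimal map from any density to its image.
\item[(iii)] If $u$ solves \eqref{MA} with Lipschitz $F_0,F_1$, then $\|\nabla u\|_{C^{1,\alpha}}\le C$, where $\alpha>0$ and $C$ depend only on $M,\Lambda,L_0,L_1$. If $F_0,F_1\in C^{k,\beta}$ with $k\ge1$ and $0<\beta<1$, then $u\in C^{k+2,\beta}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) By \eqref{growth} and $\nabla^2u\le\Lambda$, the vector $\eta=\nabla u(x)$ satisfies
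\[
\tfrac12d(\exp\zeta,\exp\eta)^2\ge\tfrac12|\eta|^2-\langle\eta,\zeta\rangle-\tfrac\Lambda2|\zeta|^2\qquad\text{for all }\zeta\in T_xM.
\]
The set of $\eta\in TM$ with this property is closed. Taking $\zeta=0$ shows that its elements are minimizing, so it is compact. By \eqref{cut} it lies in $\mathcal I$. Expanding \eqref{growth} at $z=x$ gives $W_u\ge\Lambda^{-1}$, so $T_u$ is a local diffeomorphism by \eqref{jac}. It is injective because $x$ is the only minimum point of $u+\frac12d(\cdot,T_ux)^2$. Hence it is a diffeomorphism.

(ii) Define a function $u^*$ on $M$ by
\begin{equation}\label{dual}
u^*(T_ux):=-u(x)-\tfrac12|\nabla u(x)|^2 .
\end{equation}
By \eqref{growth}, $\frac12d(z,y)^2\ge-u(z)-u^*(y)$, with equality exactly when $y=T_uz$. The integral of the right-hand side is the same for all transport maps between two given densities, and (ii) follows.

(iii) In a chart, \eqref{MA} reads $\log\det(\partial^2u+Y(x))=\psi(x)$. By (i) and the bound on $\nabla^2u$, the functions $Y$ and $\psi$ have controlled Lipschitz norms, and the eigenvalues of $\partial^2u+Y$ lie in a controlled interval $[C^{-1},C]$. On such matrices $\log\det X$ agrees with
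\[
\min\{\tr(PX)-\log\det P-\dim M\mid C^{-1}\le P\le C\},
\]
which is concave and uniformly elliptic on all symmetric matrices. Solutions of concave uniformly elliptic equations with Lipschitz dependence on $x$ obey interior $C^{2,\alpha}$ estimates (\cite[Theorems 6.6 and 8.1]{CC95}). This gives the first claim. The second holds because a $C^2$ solution of an elliptic equation of class $C^{k,\beta}$, $k\ge1$, is of class $C^{k+2,\beta}$ (\cite[Lemma 17.16]{GT01}).
\end{proof}

\section{Potentials and the parallel transport map}

From now on $G$ is a compact connected Lie group with a bi-invariant metric, realized as a matrix group, and $\pi:G\to M$ is a Riemannian submersion. We identify each tangent space of $G$ with the Lie algebra $\g$ by right translation.

Set $V:=L^2([0,1],\g)$. For $\xi\in\g$ let $\hat\xi\in V$ be the constant path, and for $h\in V$ put $\bar h:=\int_0^1h\,dt$. For $v\in V$ let $E_v$ solve $E_v'=E_vv$, $E_v(0)=1$. The \emph{parallel transport map} is
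\[
\Phi:V\to G,\qquad\Phi(v):=E_v(1).
\]
The expansion of $E_v$ in iterated integrals shows that $v\mapsto E_v$ is smooth for the uniform norm, and that
\begin{equation}\label{magnus}
\Phi(h)=\exp\Bigl(\bar h+\frac12\iint_{s<t}[h(s),h(t)]\,ds\,dt+O(|h|^3)\Bigr).
\end{equation}
If $v_n\to v$ weakly, then $E_{v_n}\to E_v$ uniformly. Indeed the paths $E_{v_n}$ are equicontinuous, and every uniform limit solves the integral equation of $E_v$.

Define an orthogonal operator on $V$ by $(R_vh)(t):=\Ad(E_v(t))h(t)$. Differentiation gives $E_{v+h}=E_{R_vh}E_v$, and hence
\begin{equation}\label{cocycle}
\Phi(v+h)=\Phi(R_vh)\,\Phi(v).
\end{equation}
If $\Phi(v)=\Phi(v')$, it follows that the affine isometry $v+h\mapsto v'+R_{v'}^{-1}R_vh$ preserves $\Phi$. We call such an isometry a \emph{gauge transformation}. Since $\Phi(\hat\xi)=\exp\xi$, every point of $V$ can be moved by a gauge transformation into the closed ball of radius $\diam G$.

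By \eqref{cocycle} we have $d\Phi_v(h)=\overline{R_vh}$, so that $\Psi:=\pi\circ\Phi$ is $1$-Lipschitz. For $\eta\in T_{\Psi(v)}M$ let $\xi\in\g$ be its horizontal lift at $\Phi(v)$, and put $\eta^v:=R_v^{-1}\hat\xi$. Then \eqref{cocycle} gives
\begin{equation}\label{lift}
|\eta^v|=|\eta|,\qquad\Psi(v+t\eta^v)=\exp t\eta .
\end{equation}
In particular each $z\in M$ has a preimage at distance $d(z,\Psi(v))$ from $v$.

For $u\in C^2(M)$ we set
\[
\tilde u:=u\circ\Psi,\qquad U(v):=\tfrac12|v|^2+\tilde u(v),\qquad A(v):=\nabla^2U(v)=I+K(v).
\]
Let $\xi=\xi(v)$ and $B=B(v)$ be the gradient and the Hessian of $u\circ\pi$ at $\Phi(v)$. From \eqref{magnus} and \eqref{cocycle} we obtain
\begin{equation}\label{hess}
\nabla\tilde u(v)=R_v^{-1}\hat\xi=(\nabla u)^v,\qquad K(v)=R_v^{-1}(\hat B+J_\xi)R_v,
\end{equation}
where $\hat Bh$ is the constant path with value $B\bar h$, and
\begin{equation}\label{J}
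(J_\xi h)(t):=\frac12\int_0^1\sgn(t-s)\,[\xi,h(s)]\,ds .
\end{equation}
Thus $K(v)$ is a Hilbert--Schmidt operator, and $\sup_v\|K(v)\|\le C\|u\|_{C^2}$. Also $\nabla\tilde u$ sends weakly convergent sequences to strongly convergent ones.

\begin{defi}
We call $u\in C^2(M)$ \emph{admissible} if there is $m>0$ with $A(v)\ge m$ for all $v\in V$. In this case we put
\[
\Lambda_+(u):=\sup_v\|A(v)\|,\qquad\Lambda_-(u):=\sup_v\|A(v)^{-1}\|,
\]
and we denote the larger of the two by $\Lambda(u)$.
\end{defi}

The admissible functions form a convex open neighborhood of $0$ in $C^2(M)$.

\begin{prop}\label{adm}
An admissible function $u$ is $\Lambda(u)$-regular, and
\[
\Lip(T_u)\le\Lambda_+(u),\qquad\Lip(T_u^{-1})\le\Lambda_-(u).
\]
If $u$ is smooth, then $u^*$ is smooth and admissible, $T_{u^*}=T_u^{-1}$ and $\Lambda_\pm(u^*)=\Lambda_\mp(u)$.
\end{prop}

\begin{proof}
Restricting $U$ to the lines in \eqref{lift} gives $0\le1+\nabla^2u\le\Lambda_+$. By \eqref{lift} and \eqref{hess},
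\begin{equation}\label{cover}
\Psi\circ\nabla U=T_u\circ\Psi .
\end{equation}
Let $x=\Psi(v)$ and $w=\nabla U(v)$. The function $v'\mapsto\tilde u(v')+\frac12|v'-w|^2$ has Hessian $A\ge\Lambda_-^{-1}$ and is critical at $v$. Therefore
\[
\tilde u(v')+\tfrac12|v'-w|^2\ge u(x)+\tfrac12|\nabla u(x)|^2+\tfrac1{2\Lambda_-}|v'-v|^2 .
\]
Choosing $v'\in\Psi^{-1}(z)$ with $|v'-w|=d(z,T_ux)$ we get \eqref{growth}.

Since $U$ is uniformly convex with bounded Hessian, $\nabla U$ is a diffeomorphism of $V$. It is $\Lambda_+$-Lipschitz. Its inverse is $\Lambda_-$-Lipschitz and is the gradient of the Legendre transform $U^*$. Any two points of $M$ have preimages at the same distance, so \eqref{cover} yields the Lipschitz bounds. Finally, by \eqref{dual},
\[
U^*(w)=\langle v,w\rangle-U(v)=\tfrac12|w|^2-\tfrac12|w-v|^2-\tilde u(v)=\tfrac12|w|^2+u^*(\Psi(w)).
\]
As $\nabla^2U^*(w)=A(v)^{-1}$, the assertions about $u^*$ follow.
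\end{proof}

\section{Principal curvatures and the Jacobian}

In this section $u$ is smooth and admissible. Let $T_{u\circ\pi}:G\to G$ be the map associated with $u\circ\pi$, and set
\[
\ell(v):=\log\Jac T_{u\circ\pi}(\Phi(v)).
\]
We show that $\ell$ plays the role of $\log\det A$. Put $\epsilon_k(t):=e^{2\pi ikt}$ for $k\in\mathbb Z$.

\begin{lem}\label{fourier}
Let $z\in\g^{\mathbb C}$ satisfy $[\xi,z]=i\nu z$. Then
\[
J_\xi(\epsilon_kz)=\frac{\nu}{2\pi k}(\epsilon_k-\epsilon_0)z\quad(k\ne0),\qquad
J_\xi(\epsilon_0z)=-\sum_{k\ne0}\frac{\nu}{2\pi k}\,\epsilon_kz .
\]
\end{lem}

\begin{proof}
The integral $\frac12\int_0^1\sgn(t-s)\epsilon_k(s)\,ds$ equals $(\epsilon_k(t)-1)/(2\pi ik)$ if $k\neq0$. If $k=0$ it equals $t-\frac12=-\sum_{k\ne0}\epsilon_k(t)/(2\pi ik)$.
\end{proof}

\begin{rem}
The compression of $-J_\xi$ to the paths of mean zero is the shape operator of the fiber $\Phi^{-1}(1)$ in the direction $\hat\xi$. So the numbers $\nu/(2\pi k)$ are its principal curvatures (cf.\ \cite{KT93}, \cite[Section 3]{Mor20}), and the symmetry $k\mapsto-k$ is its austere property.
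\end{rem}

We recall the Carleman--Fredholm determinant (\cite[Chapter 9]{Sim05}). The function $K\mapsto\det_2(I+K)$ is the continuous extension of $\det(I+K)e^{-\tr K}$ from operators of finite rank to Hilbert--Schmidt operators. It is invariant under orthogonal conjugation. Where $I+K$ is positive and invertible, the derivative of $\log\det_2(I+K)$ in the direction $K'$ is $\tr\bigl(((I+K)^{-1}-I)K'\bigr)$.

\begin{thm}\label{det}
For all $v\in V$ we have $\ell(v)=\log\det_2A(v)+\tr B(v)$.
\end{thm}

\begin{proof}
By \eqref{hess} we may replace $A(v)$ by $I+\hat B+J_\xi$. Let $K_N$ be the compression of $\hat B+J_\xi$ to the trigonometric polynomials of degree at most $N$. Let $i\nu$ run over the eigenvalues of $\ad\xi$ on $\g^{\mathbb C}$, with multiplicities. By Lemma \ref{fourier} the block of $I+K_N$ on the nonconstant modes is diagonal with entries $1+\nu/(2\pi k)$. These are positive, so $|\nu|<2\pi$. The contributions of $k$ and $-k$ to the trace cancel, so $\tr K_N=\tr B$.

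The Schur complement of this block is $B+H_N$, where $H_N$ acts on the $i\nu$-eigenspace of $\ad\xi$ as multiplication by
\[
1-\sum_{0<|k|\le N}\frac{(\nu/2\pi k)^2}{1+\nu/2\pi k}=1-\sum_{k=1}^N\frac{2\nu^2}{4\pi^2k^2-\nu^2}.
\]
This tends to $\frac\nu2\cot\frac\nu2$ as $N\to\infty$. We have
\[
\det(I+K_N)=\det(B+H_N)\prod_\nu\prod_{k=1}^N\Bigl(1-\frac{\nu^2}{4\pi^2k^2}\Bigr).
\]
Put $\Omega:=\frac12(-(\ad\xi)^2)^{1/2}$. Euler's product for the sine now gives
\[
{\det}_2A(v)\,e^{\tr B}=\det\frac{\sin\Omega}{\Omega}\,\det(B+\Omega\cot\Omega)=\det\Bigl(\cos\Omega+\frac{\sin\Omega}{\Omega}B\Bigr).
\]
In a parallel frame along the geodesic $\exp(t\xi)\Phi(v)$ the Jacobi operator of $G$ is the constant $\Omega^2$. So the last matrix sends $X$ to the value at $t=1$ of the Jacobi field with initial data $(X,BX)$. That is, it represents $dT_{u\circ\pi}$. The left-hand side is positive, and the theorem follows.
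\end{proof}

To differentiate this formula we need a trace which respects positivity. Let $P_N$ be the orthogonal projection of $V$ onto the paths which are constant on the dyadic intervals of length $2^{-N}$. Whenever the limit exists and is finite, set
\[
\Tr X:=\lim_{N\to\infty}\tr(P_NXP_N).
\]
Since $P_N$ increases to $I$, the functional $\Tr$ extends the usual trace. Moreover, if $X\ge0$ and $\Tr X$ exists, then $X$ is of trace class, and so
\begin{equation}\label{positive}
\Tr X\ge\langle Xh,h\rangle\qquad\text{for every unit vector }h .
\end{equation}
If $X$ has a bounded integral kernel $k(t,s)$ and $\tr k(t,s)$ is continuous, then $\Tr X=\int_0^1\tr k(t,t)\,dt$.

\begin{cor}\label{jacobi}
Let $v,\theta\in V$, and let $S$ be an operator such that $S-I$ is Hilbert--Schmidt and $SS^*=A(v)^{-1}$. Then
\[
\partial_\theta\ell(v)=\Tr\bigl(S^*\,\partial_\theta K(v)\,S\bigr).
\]
\end{cor}

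\begin{proof}
By \eqref{hess} and \eqref{J} the kernel of $K(v)$ is
\[
k_v(t,s)=\Ad(E_v(t))^{-1}\bigl(B+\tfrac12\sgn(t-s)\ad\xi\bigr)\Ad(E_v(s)).
\]
It depends smoothly on $v$ for the uniform norm. Since $\tr\ad\xi=0$, the function $\tr k_v(t,s)$ is continuous across the diagonal, where it equals $\tr B$. Hence $\partial_\theta\tr k_v$ is continuous too, and $K':=\partial_\theta K(v)$ satisfies $\Tr K'=\partial_\theta\tr B$.

Write $S=I+X$. Then $S^*K'S-K'=X^*K'+K'X+X^*K'X$ is of trace class, with trace $\tr((SS^*-I)K')$. Thus
\[
\Tr(S^*K'S)=\tr\bigl((A^{-1}-I)K'\bigr)+\partial_\theta\tr B,
\]
which is $\partial_\theta\ell$ by Theorem \ref{det}.
\end{proof}

The equation \eqref{MA} enters only through the following bound.

\begin{lem}\label{rhs}
There is a constant $c\ge0$, depending only on $\pi$ and equal to $0$ if the fibers of $\pi$ are minimal, with the following property. If $u$ solves \eqref{MA}, then for all $v\in V$ and all unit vectors $\theta$,
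\[
|\partial_\theta\ell(v)|\le L_0+c+(L_1+c)\,|A(v)\theta| .
\]
\end{lem}

\begin{proof}
For $\eta\in T_xM$, the horizontal lifts of the geodesic $\exp t\eta$ define a diffeomorphism $\pi^{-1}(x)\to\pi^{-1}(\exp\eta)$. Let $\chi(g,\xi)$ be the logarithm of its Jacobian at $g$, where $\xi$ is the lift of $\eta$ at $g$. Then $\chi$ is a smooth function on the horizontal bundle of $\pi$. By the first variation of volume, it vanishes if the fibers are minimal.

The map $T_{u\circ\pi}$ covers $T_u$ and restricts to these diffeomorphisms on the fibers. By \eqref{MA} and \eqref{cover},
\[
\ell(v)=F_0(\Psi(v))-F_1(\Psi(\nabla U(v)))+\chi(\Phi(v),\xi(v)).
\]
The first two terms contribute at most $L_0+L_1|A\theta|$. For the third, note that $|\xi|\le\diam M$ by Lemma \ref{finite}, and that $\xi(v)$ is the mean of $R_v\nabla\tilde u(v)$. Since $\|\partial_\theta R_v\|$ is bounded in terms of $G$, we get $|\partial_\theta\xi|\le C+|K\theta|\le C+1+|A\theta|$. The claim follows.
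\end{proof}

\section{A two-point estimate}

Let $u$ be smooth and admissible, and put
\[
D:=\max|\nabla u|=\max_x d(x,T_ux)\le\diam M .
\]

\begin{lem}\label{two}
Let $\omega\in C^2([0,R])$ satisfy
\[
\omega(0)=0,\quad\omega''\ge0,\quad\omega'(0)>\Lambda_-^{-1},\quad\omega'(R)\le1,\quad R-\omega(R)\ge2D .
\]
Then there are $v_1,v_2\in V$, $r\in(0,R)$ and a unit vector $\theta$ such that $A(v_1)\theta=A(v_2)\theta=:b$ and
\begin{gather}
|b|\le1+2D/r,\qquad|b|^2\le\Lambda_+\,\omega'(r),\label{b}\\
4\,\omega''(r)/\omega'(r)\le\partial_\theta\ell(v_1)-\partial_\theta\ell(v_2).\label{key}
\end{gather}
\end{lem}

\begin{proof}
For $v_1\ne v_2$ write
\[
p:=v_1-v_2,\quad r:=|p|,\quad\theta:=p/r,\quad q:=\nabla U(v_1)-\nabla U(v_2).
\]
Then $q-p=\nabla\tilde u(v_1)-\nabla\tilde u(v_2)$ has norm at most $2D$. On the set $0<r\le R$ consider
\[
Z:=\langle\theta,q\rangle-\omega(r)=r-\omega(r)+\langle p,q-p\rangle/r .
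\]

\emph{Step 1: $Z$ attains a negative minimum at a point with $r<R$.} The infimum $z_0$ of $Z$ is negative, because $\omega'(0)>\Lambda_-^{-1}=\inf_{v,\theta}\langle A(v)\theta,\theta\rangle$. By convexity of $U$ we have $Z\ge-\omega(r)\ge-r$, and $Z\ge0$ when $r=R$.

Take a minimizing sequence. Since $Z$ is invariant under gauge transformations, we may assume that $v_2$, and hence $v_1$, stays bounded. After passing to a subsequence, both converge weakly and $r\to r_\infty>0$. Then $q-p$ converges strongly, so $\langle p,q-p\rangle$ tends to its value $-\delta$ at the limit pair. Thus
\[
z_0=r_\infty-\omega(r_\infty)-\delta/r_\infty .
\]
As $r-\omega(r)$ is nonnegative and nondecreasing, we get $\delta>0$, and $r-\omega(r)-\delta/r$ is increasing in $r$. The limit pair has $0<|p|\le r_\infty$, so it is a minimum point. From now on $v_1,v_2$ denote this pair.

\emph{Step 2: the first variation.} Put $\beta(r):=r(\omega(r)+z_0)$. The function
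\[
r(Z-z_0)=\langle p,q\rangle-\beta(r)
\]
also has a local minimum at $(v_1,v_2)$. At this point
\[
\beta'=\langle\theta,q\rangle+r\omega'>0,\qquad\beta''=2\omega'+r\omega''>0 .
\]
Write $A_i:=A(v_i)$ and $K_i':=\partial_\theta K(v_i)$, and let $\perp$ denote the component orthogonal to $\theta$. Varying $v_1$ and $v_2$ separately gives $A_ip+q=\beta'\theta$ for $i=1,2$. Hence
\[
A_1\theta=A_2\theta=b=\omega'\theta-q^\perp/r .
\]
Since $|q^\perp|\le2D$ and $|b|^2\le\Lambda_+\langle A_1\theta,\theta\rangle=\Lambda_+\omega'$, we obtain \eqref{b}.

\emph{Step 3: the second variation.} Differentiating twice along $(v_1+th,v_2+tk)$ gives, for all $h,k\in V$,
\begin{multline}\label{second}
r\langle K_1'h,h\rangle-r\langle K_2'k,k\rangle+2\langle h-k,A_1h-A_2k\rangle\\
\ge\beta''\langle\theta,h-k\rangle^2+\frac{\beta'}r|(h-k)^\perp|^2\ge0 .
\end{multline}
For $h=\theta$ and $k=-\theta$ the third term is $8\omega'$, and the middle expression is $8\omega'+4r\omega''$. Therefore
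\begin{equation}\label{reflect}
\langle(K_1'-K_2')\theta,\theta\rangle\ge4\omega'' .
\end{equation}

The operator $A_2^{-1}A_1$ is positive and self-adjoint for the inner product $(h,k)_1:=\langle A_1h,k\rangle$, and it fixes $\theta$. Let $Q$ be its positive square root. Then
\[
Q\theta=\theta,\qquad A_2Q=A_1Q^{-1},\qquad Q^*A_2Q=A_1 .
\]
For $k=Qh$ we have
\[
\langle h-k,A_1h-A_2k\rangle=\bigl((I-Q)h,(I-Q^{-1})h\bigr)_1\le0 .
\]
So \eqref{second} shows that $X:=K_1'-Q^*K_2'Q$ is nonnegative, and \eqref{reflect} says that $\langle X\theta,\theta\rangle\ge4\omega''$.

\emph{Step 4: the trace.} Put $S_1:=A_1^{-1/2}$ and $S_2:=QS_1$, so that $S_iS_i^*=A_i^{-1}$. The operator $Q-I=(Q+I)^{-1}A_2^{-1}(A_1-A_2)$ is Hilbert--Schmidt, and in the same way so is $S_1-I$. Hence Corollary \ref{jacobi} applies to both $S_i$ and gives
\[
\partial_\theta\ell(v_1)-\partial_\theta\ell(v_2)=\Tr(S_1^*XS_1).
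\]
Now apply \eqref{positive} to the unit vector $A_1^{1/2}\theta/\sqrt{\omega'}$. This yields \eqref{key}.
\end{proof}

For $a\ge0$ we set
\begin{equation}\label{tau}
\tau(a):=a+\sqrt{2a},\qquad\Theta(a):=2\tau(a)+a\log^+\tau(a),
\end{equation}
where $\log^+:=\max(\log,0)$. Both functions are continuous and increasing. The inequality $1-s\le e^{-s-s^2/2}$ for $s=\sqrt{2a}$ shows that $\tau=\tau(a)$ satisfies
\begin{equation}\label{tauineq}
\tau-1+e^{-\tau}\ge a .
\end{equation}

\begin{prop}\label{apriori}
Let $u$ be a smooth admissible solution of \eqref{MA}, and let $a\ge(L_0+L_1+2c)D$. Then $\Lambda(u)\le e^{\Theta(a)}$. If $L_0=c=0$, then $\Lambda_+(u)\le e^{\tau(a)}$.
\end{prop}

\begin{proof}
If $D=0$ then $A=I$. So let $D>0$. By continuity in $a$ we may assume that $\lambda:=a/D>L_0+L_1+2c$. Note that $u^*$ solves \eqref{MA} with $F_0$ and $F_1$ interchanged and has the same $D$.

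Let $\kappa$ be a positive $C^1$ function on $[0,\tau]$ with $\kappa(0)=1$ and $(\log\kappa)'\ge1$, and suppose that $\Lambda_->\kappa(\tau)$. For $\mu>1$ close to $1$ define $R:=2\tau/\lambda$ and
\[
\omega(0):=0,\qquad\omega'(r):=\mu\,\kappa(\lambda r/2)/\Lambda_- .
\]
Then $\omega'(R)\le1$, and hence $\omega'(r)\le e^{\lambda r/2-\tau}$. By \eqref{tauineq},
\[
R-\omega(R)\ge\frac2\lambda(\tau-1+e^{-\tau})\ge2D .
\]
Lemmas \ref{two} and \ref{rhs} now give $s=\lambda r/2\in(0,\tau)$ and $b\in V$ with
\begin{equation}\label{ode}
\begin{gathered}
\lambda(\log\kappa)'(s)\le L_0+c+(L_1+c)|b|,\\
|b|\le1+a/s,\qquad|b|^2\le\mu\,\kappa(s)\Lambda_+/\Lambda_- .
\end{gathered}
\end{equation}

If $L_1=c=0$, the choice $\kappa(s)=e^s$ gives $\lambda\le L_0$, which is false. Thus $\Lambda_-\le e^\tau$ in this case. Applied to $u^*$, this is the second assertion.

For the first assertion we may assume $\Lambda_+\le\Lambda_-$, replacing $u$ by $u^*$ if necessary. Let $\kappa$ solve
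\[
(\log\kappa)'=\min\{\sqrt\kappa,\ 1+a/s\},\qquad\kappa(0)=1 .
\]
Since $(\kappa^{-1/2})'\ge-\frac12$, we have $(\log\kappa)'\le\sqrt\kappa\le2$ on $[0,1]$. For $s\ge1$ we have $(\log\kappa)'\le1+a/s$. So $\kappa$ exists for all $s\ge0$, and $\log\kappa(\tau)\le\Theta(a)$. If $\Lambda_->\kappa(\tau)$, then \eqref{ode} gives $|b|\le\sqrt\mu\,(\log\kappa)'(s)$, and therefore $\lambda\le\sqrt\mu\,(L_0+L_1+2c)$. This is false for $\mu$ close to $1$. Hence $\Lambda(u)=\Lambda_-\le e^{\Theta(a)}$.
\end{proof}

\section{The smoothness property}

The answer to Question A is as follows.

\begin{thm}\label{smooth}
Let $G$ be a compact connected Lie group with a bi-invariant metric, and $\pi:G\to M$ a Riemannian submersion. Let $f_0,f_1$ be positive Lipschitz probability densities on $M$, and $T$ the optimal map from $f_0$ to $f_1$. Then
\begin{enumerate}
\item[(i)] $T$ is a $C^{1,\alpha}$-diffeomorphism for some $\alpha>0$, and $T(x)$ is never a cut point of $x$;
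\item[(ii)] if $f_0,f_1\in C^{k,\beta}$ with $k\ge1$ and $0<\beta<1$, then $T$ is a $C^{k+1,\beta}$-diffeomorphism.
\end{enumerate}
\end{thm}

Every compact symmetric space is normal homogeneous, that is, of the form $G/K$ with a metric induced by a bi-invariant one. Hence:

\begin{cor}
On a compact connected symmetric space of any rank, the optimal map between smooth positive densities is a smooth diffeomorphism.
\end{cor}

\begin{proof}[Proof of Theorem \ref{smooth}]
Put $F_i:=\log f_i$, and suppose first that these are smooth. Let $\mathcal T$ be the set of $t\in[0,1]$ for which there are a smooth admissible $u$ of mean zero and $\sigma\in\mathbb R$ with
\begin{equation}\label{path}
\log\Jac T_u+\bigl((1-t)F_0+tF_1\bigr)\circ T_u-F_0+\sigma=0 .
\end{equation}
Taking $u=0$ and $\sigma=0$ we see that $0\in\mathcal T$.

We show that $\mathcal T$ is open. By \eqref{jac} and Lemma \ref{finite} (i), the linearization of \eqref{path} is $(\dot u,\dot\sigma)\mapsto\mathcal L\dot u+\dot\sigma$, where $\mathcal L$ is elliptic with principal part $\tr(W_u^{-1}\nabla^2\dot u)$ and has no term of order zero. We regard it as a map into $C^{0,1/2}(M)$, with $\dot u\in C^{2,1/2}(M)$ of mean zero. It is Fredholm of index zero. If $\mathcal L\dot u+\dot\sigma=0$, then evaluation at a maximum and at a minimum of $\dot u$ gives $\dot\sigma=0$, and the strong maximum principle gives $\dot u=0$. So the implicit function theorem applies. The nearby solutions are admissible, and they are smooth by Lemma \ref{finite} (iii).

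We show that $\mathcal T$ is closed. Since $D\le\diam M$, Proposition \ref{apriori} bounds $\Lambda(u)$ uniformly for all solutions of \eqref{path}. By Proposition \ref{adm} and Lemma \ref{finite} the pairs $(u,\sigma)$ are bounded in $C^{2,\alpha}(M)\times\mathbb R$. A $C^2$-limit of such solutions obeys the same bound on $\Lambda$, so it is admissible. It is smooth by Lemma \ref{finite} (iii).

Hence $1\in\mathcal T$. For $t=1$ we have $\sigma=0$, because $f_0$ and $f_1$ have the same mass. Thus \eqref{MA} has a smooth admissible solution.

Now let $F_0,F_1$ be only Lipschitz. By O'Neill's formula $M$ has nonnegative curvature, so the heat semigroup does not increase Lipschitz constants. Smoothing with it and adding constants, we approximate each $F_i$ uniformly by smooth $L_i$-Lipschitz logarithms of probability densities. By the same compactness as above, a subsequence of the corresponding solutions converges in $C^2$ to an admissible solution $u$ of \eqref{MA}. Lemma \ref{finite} shows that $T=T_u$ and gives (i) and (ii).
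\end{proof}

\begin{example}
The theorem applies to all compact connected Lie groups with bi-invariant metrics, to all Grassmannians, and to Stiefel and flag manifolds with normal metrics. It applies to every biquotient with the induced metric, and hence to the Gromoll--Meyer exotic $7$-sphere. Since Riemannian submersions can be composed, it also applies to the base of any Riemannian submersion from a product of round spheres, as considered in \cite{KM12}.
\end{example}

\section{The Lipschitz property}

We turn to Question B. Recall the functions $\tau$ and $\Theta$ from \eqref{tau}.

\begin{thm}\label{lip}
In Theorem \ref{smooth} suppose that the fibers of $\pi$ are minimal, as is the case when $M=G/K$ is normal homogeneous. Let $\log f_i$ be $L_i$-Lipschitz, and put $L:=L_0+L_1$. Let $a:=L\diam M$, or let $a:=L^2/\rho$ if $\Ric_M\ge\rho>0$. Then
\begin{enumerate}
\item[(i)] $T$ and $T^{-1}$ are Lipschitz with constant $e^{\Theta(a)}$;
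\item[(ii)] if $f_0$ is constant, then $T$ is Lipschitz with constant $e^{a+\sqrt{2a}}$.
\end{enumerate}
\end{thm}

For the proof we need to know how far points are moved.

\begin{lem}\label{disp}
If $\Ric_M\ge\rho>0$, every smooth admissible solution $u$ of \eqref{MA} satisfies $D\le(L_0+L_1)/\rho$.
\end{lem}

\begin{proof}
Let $x_0$ be a maximum point of $\phi:=\frac12|\nabla u|^2$, and put $\eta:=\nabla u(x_0)$. For $t$ in a neighborhood of $[0,1]$ the function $tu$ is admissible, so $T_t:=T_{tu}$ is a diffeomorphism. By the Riccati equation, $y(t):=\log\Jac T_t(x_0)$ satisfies $y''\le-\rho D^2$.

For small $s$ put $u_s:=(u+s\phi)\circ T_s^{-1}$. The first variation formula gives $\nabla u_s(T_sx)=\partial_sT_sx$. Hence $T_{u_s}\circ T_s=T_{1+s}$, and
\begin{equation}\label{flow}
\log\Jac T_{u_s}(T_sx_0)=y(1+s)-y(s).
\end{equation}
We have $\partial_su_s|_{s=0}=-\phi$ and $\nabla\phi(x_0)=0$. Differentiating \eqref{flow} at $s=0$ by means of \eqref{jac}, we get at $x_0$
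\[
-\tr(W_u^{-1}\nabla^2\phi)+d(\log\Jac T_u)(\eta)=y'(1)-y'(0)\le-\rho D^2 .
\]
The first term is nonnegative. Since $\nabla^2u(\eta)=\nabla\phi=0$, we have $|dT_u(\eta)|=|\eta|=D$. So by \eqref{MA} the second term is at least $-(L_0+L_1)D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
Here $c=0$. The proof of Theorem \ref{smooth} gave $T=T_u$, where $u$ is a $C^2$-limit of smooth admissible solutions whose data have the Lipschitz constants $L_0$ and $L_1$. For these solutions $LD\le a$, by $D\le\diam M$ or by Lemma \ref{disp}. The bounds of Proposition \ref{apriori} pass to the limit, and Proposition \ref{adm} completes the proof.
\end{proof}

\begin{example}\label{sphere}
On the unit sphere $S^n$, $n\ge2$, the optimal map from the uniform density to a density with $L$-Lipschitz logarithm satisfies
\[
\Lip(T)\le\exp\Bigl(\frac{L^2}{n-1}+\frac{\sqrt2\,L}{\sqrt{n-1}}\Bigr).
\]
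Neither term can be improved in order, even by maps which are not optimal. To see this, rescale the sphere so that $\rho=1$, and take the density $e^{L|x_1|}/Z_n$ with respect to the uniform probability measure. Suppose that a $C$-Lipschitz map pushes the uniform measure to this one. The preimage of the hemisphere $\{x_1\le0\}$ has measure $\frac12$, and its $\varepsilon/C$-neighborhood is mapped into the $\varepsilon$-neighborhood of that hemisphere. Letting $\varepsilon\to0$, the isoperimetric inequality gives $C\ge Z_n$. As $n\to\infty$, $Z_n$ tends to the mean of $e^{L|x|}$ for the standard Gaussian measure on $\mathbb R$. This mean is at least $e^{L^2/2}$ and at least $e^{\sqrt{2/\pi}\,L}$.
\end{example}

\begin{example}
With the Hilbert--Schmidt metric, $SU(n)$ has Ricci curvature $n/2$. So the optimal map from the Haar measure to a density with $L$-Lipschitz logarithm has Lipschitz constant at most $\exp(2L^2/n+2L/\sqrt n)$. This stays bounded as $n\to\infty$ whenever $L=O(\sqrt n)$.
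\end{example}

\section{Open problems}

By Theorem \ref{lip} (ii) and Example \ref{sphere}, the best coefficient of $L^2/\rho$ in the exponent lies between $\frac12$ and $1$. When both densities vary, our exponent contains in addition the term $a\log^+\tau(a)$, which comes from the component $q^\perp$ in Lemma \ref{two}. We do not know whether it is needed.

\begin{problem}
Find the best constants in Theorem \ref{lip}.
\end{problem}

Our argument differentiates the equation once, and so it says nothing about densities which are only H\"older continuous. It also uses the flat total space $V$ in an essential way. It would be interesting to have an intrinsic form of Lemma \ref{two} which is valid on every closed manifold of nonnegative cross-curvature.

\end{document}
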